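\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\rn}{\mathbb R^n}
\newcommand{\sn}{S^{n-1}}
\newcommand{\kno}{\mathcal K^n_o}
\newcommand{\conv}{\operatorname{conv}}
\numberwithin{equation}{section}

\begin{document}

\title{The Aleksandrov Problem for Curvature Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Aleksandrov characterized the measures on the sphere that are radial projections of the Gauss curvature of a convex body. We solve the corresponding problem for all the other curvature measures of Federer, including the mean curvature, for arbitrary Borel data. We give two necessary and sufficient conditions. The first is a family of inequalities indexed by star bodies. The second says that the solutions of certain finite problems, which are always solvable, are asymptotically in convex position; it also reconstructs the body. Both come from interpreting curvature as demand in a stable marriage problem between flats and rays.
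\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{From Integral Curvature to Curvature Measures}

The boundary of a convex body $K\subset\rn$ carries the curvature measures $C_0(K,\cdot),\ldots,C_{n-1}(K,\cdot)$ of Federer \cite{Fed}. The first is the Gauss curvature measure, $C_{n-2}$ is the mean curvature measure, and the last is surface area. If $K$ belongs to the class $\kno$ of convex bodies with the origin in their interiors, then its radial map $r_K(u)=\rho_K(u)u$ transfers these measures to the sphere:
\begin{equation}\label{defJ}
J_j(K,\omega):=C_j(K,r_K(\omega)),\qquad \omega\subset\sn .
\end{equation}

The measure $J_0$ is the integral curvature, and Aleksandrov \cite{Al} determined its range. His theorem is by now well understood. Oliker \cite{Ol} and Bertrand \cite{Be1} derived it from optimal transport. B\"or\"oczky, Lutwak, Yang, Zhang and Zhao \cite{GIP} extended it to the Gauss Image Problem; see also \cite{Be2}. Semenov \cite{Sem} studied the purely discrete version and identified its combinatorial content: solvability is governed by an assignment problem, and the weak form of Aleksandrov's condition is the condition in Hall's marriage theorem. All of this concerns the order $j=0$. Here we consider the other orders.

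\smallskip
\noindent\textbf{The Aleksandrov Problem of Order $j$.} \textit{Let $1\le j\le n-1$. Which finite Borel measures $\mu$ on $\sn$ satisfy
\begin{equation}\label{problem}
\mu=J_j(K,\cdot)
\end{equation}
for some $K\in\kno$? How can $K$ be recovered from $\mu$?}
\smallskip

For smooth bodies and a measure with density $f$, equation \eqref{problem} reads
\[
H_{n-1-j}(\kappa)\,\rho^{\,n-2}\sqrt{\rho^2+|\nabla\rho|^2}=f,
\]
where $\rho=\rho_K$ and $H_k(\kappa)$ is the $k$-th normalized elementary symmetric function of the principal curvatures.

This is the counterpart for curvature measures of the Christoffel--Minkowski problem; see \cite{HYZ} for a survey of such questions. To our knowledge, uniqueness goes back to Schneider \cite{Sch78}. The closest results on existence concern smooth positive densities and $k=n-1-j\geq1$. Guan, Lin and Ma \cite{GLM} found a convex solution when $|x|^{n/k}f(x/|x|)^{-1/k}$ is a convex function. Guan, Li and Li \cite{GLL} found a $k$-convex star-shaped solution for every such density, but that solution need not be convex. We know of no earlier necessary and sufficient condition for general measures, even for the mean curvature in $\mathbb R^3$.

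\subsection{Two Conditions}\label{conditions}

Aleksandrov's condition consists of linear inequalities for $\mu$. Nothing of this kind can work for $j\geq1$: the solvable measures form a non-convex cone whose convex hull is weakly dense among all finite measures (Proposition \ref{nonconvex}). Our conditions use an extension of $J_j$ to sets that are not convex.

A \textit{star set} is a compact set $A=\{ru: u\in\sn,\ 0\le r\le\rho_A(u)\}$. It is a \textit{star body} if $\rho_A$ is continuous and positive. A \textit{probe} is a pair $z=(F,v)$, where $F$ is an affine subspace of dimension $n-j$ and $v$ is a unit vector parallel to $F$. Probes carry a measure $m$ that is invariant under rigid motions. For almost every probe whose flat meets $A$, the function $x\cdot v$ has a unique maximizer $p_A(z)$ on $A\cap F$. We call it the \textit{contact point} and set
\begin{equation}\label{defext}
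J_j(A,\omega):=m\big\{z : A\cap F\neq\varnothing,\ p_A(z)/|p_A(z)|\in\omega\big\}.
\end{equation}
By the local Crofton formula, $m$ can be normalized so that \eqref{defext} agrees with \eqref{defJ} on $\kno$. For a smooth non-convex body, \eqref{defext} is not the signed curvature integral used in \cite{GLL}.

We write $|\nu|$ for the total mass of a measure $\nu$. A \textit{gauge} is a nonnegative, convex, positively $1$-homogeneous function on $\rn$.

\smallskip
\noindent\textbf{Aleksandrov relation of order $j$.} A measure $\mu$ satisfies this relation if $|J_j(L,\cdot)|\le|\mu|$ for every star body $L$ such that
\begin{equation}\label{test}
\int g(r_L(u))\,dJ_j(L,u)\le\int g(r_L(u))\,d\mu(u)\qquad\text{for all gauges }g.
\end{equation}

In words, place $\mu$ on the boundary of $L$. If it outweighs the curvature of $L$ when both are weighted by any gauge, then it must also outweigh it in total mass.

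The second condition is discrete. Formula \eqref{defext} describes a two-sided market. A probe ranks the rays from the origin by the value of $x\cdot v$ at the point where its flat crosses them. A ray $u$ prefers probes that cross it near the origin, and admits those that cross within distance $\rho_A(u)$. Every probe takes the best ray that admits it, and $J_j(A,\cdot)$ is the resulting demand. Thus prescribing $J_j$ means finding admission cutoffs that fill given quotas. This is the stable marriage problem of Gale and Shapley \cite{GS}, in the cutoff form of Azevedo and Leshno \cite{AL}. It takes over the role that the assignment problem plays in order zero.

To make the market finite, let $0<\eps<1/2$. Choose a maximal $\eps^2$-separated set $v_1,\ldots,v_N\in\sn$ and a Borel partition $P_1,\ldots,P_N$ of $\sn$ with $|u-v_i|\le\eps^2$ for $u\in P_i$. Let $E_i$ be the ellipsoid of revolution with major axis $[0,v_i]$ whose other semi-axes equal $\eps$.

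\smallskip
\noindent\textbf{The Marriage Problem.} \textit{Find $r_1,\ldots,r_N>0$ such that the set $A_\eps=\bigcup_i r_iE_i$ satisfies}
\begin{equation}\label{marriage}
m\{z: p_{A_\eps}(z)\in r_iE_i\}=\mu(P_i)+\eps^{4n},\qquad i=1,\ldots,N.
\end{equation}

For every $\mu$ this problem has exactly one solution, and a monotone iteration converges to it (Proposition \ref{GS}). We put
\[
Q_\eps=\conv\{r_1v_1,\ldots,r_Nv_N\},\qquad \Delta_\eps=\max_i\frac{\rho_{Q_\eps}(v_i)}{r_i}\geq1 .
\]
The number $\Delta_\eps$ measures how far the points $r_iv_i$ are from lying on the boundary of their convex hull.

\subsection{Main Results}

The measure $J_j(K,\cdot)$ is never concentrated on a closed hemisphere (Lemma \ref{basic}), so the hypothesis of the next theorem is necessary.

\begin{thm}[Existence and reconstruction]\label{main}
Let $1\le j\le n-1$, and let $\mu$ be a finite Borel measure on $\sn$ that is not concentrated on a closed hemisphere. The following are equivalent.
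\begin{itemize}
\item[(a)] There is $K\in\kno$ with $\mu=J_j(K,\cdot)$.
\item[(b)] The measure $\mu$ satisfies the Aleksandrov relation of order $j$.
\item[(c)] $\Delta_\eps\to1$ as $\eps\to0$.
\end{itemize}
If they hold, then $K$ is unique and the polytopes $Q_\eps$ converge to $K$. In \textup{(b)} it suffices to consider smooth star bodies, or polyhedral ones.
\end{thm}

In particular, whenever such a measure is not a curvature measure, a single star-shaped polyhedron witnesses this. The next theorem shows that, for large classes of data, convexity is the only obstruction.

\begin{thm}[Star-shaped solutions]\label{star}
Let $\mu$ be a finite Borel measure on $\sn$.
\begin{itemize}
\item[(i)] If $j=1$, then $\mu=J_1(A,\cdot)$ for some star set $A$, and there is a largest such set $A_\mu$.
\item[(ii)] If $1\le j\le n-1$ and $\mu$ has a positive continuous density $f$, then $\mu=J_j(A_\mu,\cdot)$ for exactly one star body $A_\mu$. If $\log f$ is $\ell$-Lipschitz, then $\log\rho_{A_\mu}$ is $\ell/j$-Lipschitz.
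\end{itemize}
In both cases, \eqref{problem} has a solution $K\in\kno$ if and only if $A_\mu\in\kno$, and then $K=A_\mu$.
\end{thm}

For $n=3$, part (i) realizes every finite measure as a mean curvature measure in the sense of \eqref{defext}.

Condition (c) and Theorem \ref{star} follow the pattern of the solution of Christoffel's problem by Firey \cite{Fi} and Berg \cite{Berg}: a canonical transform of $\mu$ must be convex. Their transform is linear and has a closed form, while ours is nonlinear and is obtained as a limit. We do not claim that either of our conditions is easy to verify for a given measure.

\subsection{Comments on the proofs}

We do not use a variational formulation. Its place is taken by a comparison inequality for star sets (Lemma \ref{comp}), whose proof is the standard argument that colleges which relax their admission standards lose no students as a group. After integration, it gives inequalities that are affine in the gauge of the unknown body. Testing these on non-convex perturbations and applying a fixed point theorem yields (b) in Section \ref{secrel}. This use of monotonicity goes back to Minty \cite{Mi}.

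Section \ref{secmar} solves the Marriage Problem by an iteration of the kind used in \cite{GS,KC} for markets and in \cite{OP} for the Monge--Amp\`ere equation. Section \ref{secconv} proves the equivalence of (a) and (c) by an iteration over level sets in the manner of De Giorgi. Section \ref{secstar} proves Theorem \ref{star}, using in part (ii) the Lipschitz-constraint method of Hartman and Stampacchia \cite{HS}. The description of curvature measures of convex bodies by touching flats is classical \cite{Fed,Sch78}.

\section{Preliminaries}\label{secprel}

Our reference for convexity is \cite{Sch}. Throughout, $n\geq2$ and $1\le j\le n-1$ are fixed, and we write $J(A)$ for the measure $J_j(A,\cdot)$. The unit ball is $B$, spherical Lebesgue measure is $\sigma$, and $\bar x=x/|x|$. We normalize the curvature measures so that $J(B)=\sigma$.

For a gauge $g$ let $\|g\|=\max_{\sn}g$. Then $g$ is $\|g\|$-Lipschitz, and $g(u)\geq\|g\|(u\cdot e)_+$ for some $e\in\sn$. Hence, if $\nu$ is not concentrated on a closed hemisphere,
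\begin{equation}\label{cnu}
\int g\,d\nu\geq c_\nu\|g\|,\qquad\text{where }\ c_\nu:=\min_{e\in\sn}\int(u\cdot e)_+\,d\nu(u)>0 .
\end{equation}
The gauge of $K\in\kno$ is the one that equals $1/\rho_K$ on $\sn$.

The measure $m$ is obtained by choosing $F$ according to the invariant measure on flats, and then choosing $v$ uniformly. For a compact set $A$ put
\[
H_A(F,v)=\max\{x\cdot v: x\in A\cap F\},
\]
with $\max\varnothing=-\infty$. This function is upper semicontinuous. For fixed $F$ meeting $A$ it is a support function in $v$, so the maximizer $p_A(z)$ is unique for almost every $v$. The map $p_A$ has a Borel graph and is therefore measurable. It never takes values in the interior of $A$. Almost every flat misses the origin, so \eqref{defext} makes sense. For its agreement with \eqref{defJ}, see Theorem \ref{crofton}.

The dilation $(F,v)\mapsto(tF,v)$ multiplies $m$ by $t^j$. Consequently
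\begin{equation}\label{hom}
J(tA)=t^jJ(A),\qquad |J(A)|=m\{z: A\cap F\ne\varnothing\}.
\end{equation}
In particular, $|J(A)|$ increases with $A$, and the probes that meet $tB$ have measure $t^j|\sigma|$. Also, $J$ commutes with rotations.

\begin{lem}\label{basic}
\textup{(i)} If a convex body $K$ contains $aB$ and a point of norm $R$, then $|J(K)|\geq c_nRa^{j-1}$. If $j=1$, the bound $|J(A)|\geq c_nR$ holds for every star set $A$ with a point of norm $R$.

\textup{(ii)} Given $\eta,R>0$, there is $c>0$ with the following property. If $K\subset RB$ is a convex body and $D\subset RB$ is a ball of radius $\delta$ at distance at least $\eta$ from $K$, then the probes that meet $D$ and miss $K$ have measure at least $c\delta^j$.

\textup{(iii)} If $L$ is a star body, then $J(L)$ is not concentrated on a closed hemisphere.
\end{lem}

\begin{proof}
(i) On compact convex sets, the measure of the probes that meet the set is a fixed multiple of the $j$-th intrinsic volume. The body $K$ contains a $j$-simplex of volume $Ra^{j-1}/j!$, and $A$ contains a segment of length $R$.

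(ii) Choose a unit vector $e$ with $(x-y)\cdot e\geq\eta$ for $x\in D$ and $y\in K$. Consider the linear subspaces of dimension $n-j$ on which $|w\cdot e|\le\eta|w|/(4R)$. They form a set whose measure is positive and independent of $e$. No flat parallel to one of them meets both $D$ and $K$. For each direction, the flats meeting $D$ have measure proportional to $\delta^j$.

(iii) Let $aB\subset L\subset RB$ and $e\in\sn$. The probes that meet $\frac a4B$ and have $|v-e|<a/(4R)$ form a set of positive measure. For these $H_L(z)\geq a/4$, and hence $p_L(z)\cdot e>0$.
\end{proof}

\section{Comparison and Continuity}

\begin{lem}[Comparison]\label{comp}
Let $A,A'$ be star sets, let $t>0$, and put $U=\{\rho_A>t\rho_{A'}\}$. Then
\[
t^jJ(A',U)\le J(A,U).
\]
\end{lem}

\begin{proof}
By \eqref{hom} we may assume that $t=1$. Discard the null set of probes for which one of the two contact points is not unique. Suppose that $x=p_{A'}(z)$ has $\bar x\in U$. Then $x\in A$, so $y=p_A(z)$ exists and $y\cdot v\geq x\cdot v$. If $\bar y\notin U$, then $y\in A'$, and uniqueness forces $y=x$. This contradicts $\bar x\in U$. Thus every probe counted on the left is counted on the right.
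\end{proof}

\begin{cor}\label{mono}
Let $A,A'$ be star bodies and $s=\rho_A/\rho_{A'}$. Let $\Phi$ be a nondecreasing $C^1$ function on an interval containing $1$ and the range of $s$, with $\Phi(1)=0$. Then
\[
\int\Phi(s)\,dJ(A')\le\int\Phi(s)\,dJ(A).
\]
\end{cor}

\begin{proof}
For $t>1$, Lemma \ref{comp} gives $J(A',\{s>t\})\le J(A,\{s>t\})$. For $t<1$, the same lemma with the two sets exchanged gives $J(A,\{s<t\})\le J(A',\{s<t\})$. Now integrate the identity
\[
\Phi(s)=\int_{t>1}\Phi'(t)\mathbf 1_{\{s>t\}}\,dt-\int_{t<1}\Phi'(t)\mathbf 1_{\{s<t\}}\,dt .\qedhere
\]
\end{proof}

\begin{prop}[Uniqueness]\label{uniq}
Let $A,A'$ be star sets with $J(A)\le J(A')$. Then $A\subset A'$ in each of the following cases:
\begin{itemize}
\item[(i)] $A$ and $A'$ are star bodies, and $J(A)$ has full support;
\item[(ii)] $A$ is a star body and $A'\in\kno$;
\item[(iii)] $j=1$ and $A'\in\kno$.
\end{itemize}
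\end{prop}

\begin{proof}
Let $t>1$ and $U=\{\rho_A>t\rho_{A'}\}$. We have $t^jJ(A',U)\le J(A,U)\le J(A',U)$, so $J(A,U)=0$. It suffices to show that $U$ is empty. In case (i) this holds because $U$ is open.

In the other two cases, suppose that $U\neq\varnothing$. Then a set of probes of positive measure meets $A$ and misses $tA'$. In case (ii) this follows from Lemma \ref{basic}(ii). In case (iii), take the hyperplanes that strictly separate a point of $A\setminus tA'$ from $tA'$. The contact points of these probes with $A$ have directions in $U$, which contradicts $J(A,U)=0$.
\end{proof}

\begin{lem}\label{left}
For every star set $A$, we have $\sup_{t<1}H_{tA}(z)=H_A(z)$ for almost every $z$.
\end{lem}

\begin{proof}
Let $E$ be the set where equality fails. Its dilate $sE$ is the set of $z$ for which the nondecreasing function $t\mapsto H_{tA}(z)$ is not left-continuous at $s$. Each $z$ therefore belongs to $sE$ for at most countably many $s$. By Fubini's theorem, $\int_1^2s^jm(E)\,ds=0$.
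\end{proof}

\begin{lem}[Continuity]\label{cont}
Let $A$ and $A_k$ be star sets. Then $J(A_k)\to J(A)$ weakly in each of the following cases:
\begin{itemize}
\item[(i)] $A$ is a star body and $\rho_{A_k}\to\rho_A$ uniformly;
\item[(ii)] $j=1$ and $A_k\to A$ in the Hausdorff metric.
\end{itemize}
\end{lem}

\begin{proof}
We first show that $\liminf H_{A_k}(z)\geq H_{tA}(z)$ whenever $t<1$ and $0\notin F$. In case (i) this holds because $tA\subset A_k$ for large $k$. In case (ii), let $x\in tA\cap F$ and choose $y_k\in A_k$ with $y_k\to x/t$. The point $x/t$ lies strictly beyond the hyperplane $F$. So for large $k$ the segments $[0,y_k]\subset A_k$ cross $F$, at points that tend to $x$.

By Lemma \ref{left}, $\liminf H_{A_k}(z)\geq H_A(z)$ for almost every $z$. In both cases, every neighborhood of $A$ contains $A_k$ for large $k$. Thus a flat that misses $A$ eventually misses $A_k$. For almost every other probe, each limit point of $p_{A_k}(z)$ is a maximizer on $A\cap F$, so $p_{A_k}(z)\to p_A(z)\neq0$. Only the probes that meet a fixed ball matter, and dominated convergence applies.
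\end{proof}

\section{The Aleksandrov Relation of Order $j$}\label{secrel}

For a star body $L$, define the signed measure
\[
\nu_L=\rho_L\,\big(\mu-J(L)\big).
\]
Condition \eqref{test} says that $\int g\,d\nu_L\geq0$ for every gauge $g$.

\begin{prop}[Necessity]\label{nec}
If $\mu=J(K)$ with $K\in\kno$, then $\mu$ satisfies the Aleksandrov relation of order $j$.
\end{prop}

\begin{proof}
Let $g$ be the gauge of $K$. Apply Corollary \ref{mono} to $A=K$, $A'=L$ and $\Phi(s)=1-1/s$. Since $\Phi(s)=1-g\rho_L$, we get
\[
|\mu|-|J(L)|\geq\int g\,d\nu_L .
\]
If $L$ satisfies \eqref{test}, the right side is nonnegative.
\end{proof}

\begin{thm}[Sufficiency]\label{suff}
Suppose that $\mu$ is not concentrated on a closed hemisphere and satisfies the Aleksandrov relation of order $j$. Then $\mu=J(K)$ for some $K\in\kno$.
\end{thm}

\begin{proof}
Suppose not. Fix $t>0$ with $t^j|\sigma|\le c_\mu/2$, and put $M=2|\mu|/(tc_\mu)$. By \eqref{cnu}, every gauge satisfies
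\begin{equation}\label{ball}
\int(tg-1)\,d(\mu-t^j\sigma)\geq\tfrac12tc_\mu\|g\|-|\mu|=\Big(\frac{\|g\|}M-1\Big)|\mu| .
\end{equation}
Using Lemma \ref{basic}(i), choose $c\in(0,M)$ so small that $ct<1/2$ and that every convex body containing $\frac1{4M}B$ and a point of norm $1/c$ has $|J|>2^j|\mu|$.

Let $G$ be the set of gauges with $c\le g\le4M$ on $\sn$. It is a compact convex subset of $C(\sn)$. For $g\in G$ and a continuous function $\psi>-1$, let $L(g,\psi)$ be the star body with radial function $(1+\psi)/g$. Then $K_g:=L(g,0)$ belongs to $\kno$.

\smallskip
\textit{Step 1: gauges of large norm.} Let $0\le\tau<1$. The ratio of the radial functions of $L(g,\psi)$ and $L(g,\tau\psi)$ is $s=(1+\psi)/(1+\tau\psi)$. Moreover, $\psi=(s-1)/(1-\tau s)$ is an increasing function of $s$ that vanishes at $s=1$. By Corollary \ref{mono},
\[
\int\psi\,dJ(L(g,\tau\psi))\le\int\psi\,dJ(L(g,\psi)).
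\]
For $\psi=tg-1$ we have $L(g,\psi)=tB$. So \eqref{ball} gives
\begin{equation}\label{segment}
\int\psi\,d\big(\mu-J(L(g,\tau\psi))\big)\geq\Big(\frac{\|g\|}M-1\Big)|\mu|\qquad(\psi=tg-1,\ 0\le\tau\le1).
\end{equation}

\smallskip
\textit{Step 2: a test body for each gauge.} For each $g\in G$ we have $\mu\ne J(K_g)$, so some $\psi\in C(\sn)$ satisfies $\int\psi\,d(\mu-J(K_g))>0$. By Lemma \ref{cont}, the same $\psi$ works for all nearby gauges. When $\|g\|>2M$, the function $tg-1$ works, by \eqref{segment} with $\tau=0$. The inequality is linear in $\psi$. A finite partition of unity on $G$ therefore gives a continuous map $g\mapsto\psi_g\in C(\sn)$ such that
\[
\int\psi_g\,d(\mu-J(K_g))>0\ \text{ for all }g\in G,\qquad\psi_g=tg-1\ \text{ if }\|g\|\geq3M .
\]
By compactness and Lemma \ref{cont}, there is $\tau_0\in(0,1/2]$ such that, for all $g\in G$,
\[
\tau_0\psi_g\geq-\tfrac12,\qquad\int\psi_g\,d\big(\mu-J(L(g,\tau_0\psi_g))\big)>0 .
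\]
Let $\tau(g)=\tau_0$ for $\|g\|\le3M$, and let $\tau(g)$ increase linearly in $\|g\|$ from $\tau_0$ to $1$ on $[3M,4M]$. Put
\[
L_g=L(g,\tau(g)\psi_g),\qquad\Gamma(g)=\tau(g)\int\psi_g\,d(\mu-J(L_g)).
\]
The radial function of $L_g$ depends continuously on $g$. By the choice of $\tau_0$ and by \eqref{segment},
\begin{equation}\label{gamma}
\Gamma(g)>0\ \text{ for all }g\in G,\qquad\Gamma(g)\geq2\tau(g)|\mu|\ \text{ if }\|g\|\geq3M .
\end{equation}
Since $g\rho_{L_g}=1+\tau(g)\psi_g$, we also have
\begin{equation}\label{identity}
\int g\,d\nu_{L_g}=|\mu|-|J(L_g)|+\Gamma(g).
\end{equation}

\smallskip
\textit{Step 3: the contradiction.} By Lemmas \ref{cont} and \ref{VI}, there is $g\in G$ such that $L=L_g$ satisfies
\begin{equation}\label{vi}
\int(g'-g)\,d\nu_L\geq0\qquad\text{for all }g'\in G .
\end{equation}
Write $\tau=\tau(g)$. We claim that
\begin{equation}\label{claim}
|J(L)|\le|\mu| .
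\end{equation}
If $\|g\|=4M$, then $L=tB$ and $|J(L)|\le c_\mu/2\le|\mu|$. If $\|g\|<4M$, then $g+\delta h\in G$ for every gauge $h$ and all small $\delta>0$. By \eqref{vi}, the body $L$ then satisfies \eqref{test}, and the Aleksandrov relation gives \eqref{claim}.

From \eqref{gamma}, \eqref{identity} and \eqref{claim} we get $\int g\,d\nu_L\geq\Gamma(g)>0$. In view of \eqref{vi}, no multiple $(1-\delta)g$ with $\delta>0$ lies in $G$. Hence $\min_{\sn}g=c$, and $|J(K_g)|>2^j|\mu|$ by the choice of $c$.

If $\tau\le1/2$, then $\tau\psi_g\geq-1/2$. So $L\supset\frac12K_g$, which contradicts \eqref{claim}. If $\tau>1/2$, then $\|g\|>3M$ and $\rho_L=(1-\tau)/g+\tau t$. Taking $g'(x)=c|x|$ in \eqref{vi}, we obtain
\[
|\mu|<\Gamma(g)\le\int g\,d\nu_L\le c\int\rho_L\,d\mu\le(1-\tau+ct)|\mu|<|\mu| .
\]
This is again a contradiction.
\end{proof}

\begin{prop}\label{open}
Suppose that $\mu$ violates the Aleksandrov relation of order $j$. Then there is a star body $L$ with the following property. If $\mu'$ is weakly close to $\mu$ and $\rho_{L'}$ is uniformly close to $\rho_L$, then the star body $L'$ violates the relation for $\mu'$.
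\end{prop}

\begin{proof}
Let $L_0$ satisfy \eqref{test} and $|J(L_0)|>|\mu|$. Put $L=sL_0$, with $s<1$ so close to $1$ that $|J(L)|>|\mu|$. By Lemma \ref{basic}(iii) and \eqref{cnu},
\[
\int g\,d\nu_L\geq s(1-s^j)\int g\rho_{L_0}\,dJ(L_0)\geq c\|g\|
\]
for some $c>0$ and all gauges $g$. The gauges with $\|g\|=1$ form a compact subset of $C(\sn)$. By Lemma \ref{cont}, both strict inequalities survive small changes of $L$ and $\mu$.
\end{proof}

Hence it suffices to test the relation on any uniformly dense class of star bodies, such as the smooth or the polyhedral ones. We can also justify the statement made at the start of Subsection \ref{conditions}.

\begin{prop}\label{nonconvex}
The cone $\{J(K):K\in\kno\}$ is not convex, and its convex hull is weakly dense among all finite Borel measures on $\sn$.
\end{prop}

\begin{proof}
For $e\in\sn$ and small $\delta>0$ let $K_\delta=\conv(\delta B\cup\{e\})$. Then $|J(K_\delta)|\geq c_n\delta^{j-1}$. A point $x\in K_\delta$ with $|\bar x-e|\geq\theta$ has $|x|\le2\delta/\theta$, so
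\[
J(K_\delta,\{u:|u-e|\geq\theta\})\le(2\delta/\theta)^j|\sigma| .
\]
Thus $J(K_\delta)/|J(K_\delta)|$ tends to the Dirac measure at $e$, which proves density.

If the cone were convex, it would itself be dense. By Propositions \ref{nec} and \ref{open}, every measure would then satisfy the Aleksandrov relation. By Theorem \ref{suff}, some $J(K)$ would have atoms. This is impossible, since the flats through a given point form a null set.
\end{proof}

\section{The Marriage Problem}\label{secmar}

We use the notation of Subsection \ref{conditions}. Write $q_i=\mu(P_i)+\eps^{4n}$ for the quotas. Since $N\le C_n\eps^{-2(n-1)}$, the total added mass is
\begin{equation}\label{floor}
\beta:=N\eps^{4n}=O(\eps^{2n+2}).
\end{equation}
For $r\in[0,\infty)^N$, let
\[
A(r)=\bigcup_ir_iE_i,\qquad D_i(r)=m\{z:p_{A(r)}(z)\in r_iE_i\}.
\]
We say that the probes counted by $D_i$ \textit{choose} $i$.

\begin{lem}\label{demand}
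Almost every probe that meets $A(r)$ chooses exactly one index, so that $\sum_iD_i(r)=|J(A(r))|$. The function $D_i$ is continuous and homogeneous of degree $j$. It is nondecreasing in $r_i$ and nonincreasing in $r_l$ for $l\neq i$.
\end{lem}

\begin{proof}
Almost no probe chooses an index with $r_i=0$. Suppose that a probe chooses both $i$ and $l$, with $r_i,r_l>0$. Then its contact point with $r_iE_i$ lies in $\partial(r_iE_i)\cap\partial(r_lE_l)$. The two ellipsoids are distinct, so this set has zero surface area. The measure $C_j(r_iE_i,\cdot)$ is absolutely continuous with respect to surface area. Hence such probes form a null set.

It follows that, up to a null set, $z$ chooses $i$ exactly when $H_{r_iE_i}(z)>H_{r_lE_l}(z)$ for all $l\ne i$. This gives monotonicity, and homogeneity follows from the scaling of $m$.

Fix $r$. For almost every $z$, each function $s\mapsto H_{sE_l}(z)\in[-\infty,\infty)$ is continuous at $s=r_l$, and is identically $-\infty$ nearby if its value there is $-\infty$. Indeed, continuity from the right follows from compactness, and continuity from the left is Lemma \ref{left}. So the choice of almost every probe is constant near $r$. By dominated convergence, $D_i$ is continuous.
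\end{proof}

\begin{prop}\label{GS}
The Marriage Problem has exactly one solution. It is the limit of the following iteration. Start from $r=0$, run through the indices cyclically, and at each step raise $r_i$ until $D_i(r)=q_i$.
\end{prop}

\begin{proof}
Raising $r_i$ does not increase the other demands, so $D_l\le q_l$ for all $l$ throughout the iteration. Also
\[
r_i^j|J(E_i)|\le|J(A(r))|=\sum_lD_l(r).
\]
This shows that each step can be carried out and that $r$ stays bounded. The increasing sequence of vectors $r$ therefore converges. Its limit satisfies $D_i(r)=q_i$ for every $i$, by continuity. Since $q_i>0$, every $r_i$ is positive.

Let $r$ and $r'$ be two solutions, and let $t=\max_lr_l/r_l'$ be attained at $i$. Then $q_i=D_i(r)\geq D_i(tr')=t^jq_i$, so $t\le1$. By symmetry, $r=r'$.
\end{proof}

From now on $r$ is this solution and $A_\eps=A(r)$. At angle $\theta<\pi/2$ from $v_i$, the radial function of $E_i$ equals
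\[
\frac{\cos\theta}{\cos^2\theta+\sin^2\theta/(4\eps^2)} .
\]
From this formula and the definition of $E_i$ we obtain
\begin{equation}\label{petal}
E_i\subset B,\qquad E_i\subset[0,v_i]+\eps B,\qquad(1-\eps^2)u\in E_i\ \text{ for }u\in P_i .
\end{equation}

\begin{lem}\label{weak}
If $\max_ir_i$ stays bounded along a sequence $\eps\to0$, then $J(A_\eps)\to\mu$ weakly along this sequence.
\end{lem}

\begin{proof}
By \eqref{petal}, a point $y\in r_iE_i$ satisfies $|\bar y-v_i|\le2\eps r_i/|y|$. The probes whose contact point lies in $\sqrt\eps B$ have measure at most $\eps^{j/2}|\sigma|$. For all the others, the direction of the contact point is within $O(\sqrt\eps)$ of the chosen $v_i$. Hence, for continuous $\varphi$,
\[
\int\varphi\,dJ(A_\eps)=\sum_iq_i\varphi(v_i)+o(1)=\int\varphi\,d\mu+o(1).\qedhere
\]
\end{proof}

\begin{lem}\label{sandwich}
Let $K$ be a convex body with $aB\subset K\subset RB$ and gauge $g$. Put $\gamma=2\eps R/a$ and $\alpha_i=\log(r_i/\rho_K(v_i))$.
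\begin{itemize}
\item[(i)] If $x\in r_iE_i$, then $g(x)\le e^{\alpha_i+\gamma}$.
\item[(ii)] If $\bar x\in P_i$ and $g(x)\le e^{\alpha_i-\gamma}$, then $x\in r_iE_i$.
\end{itemize}
\end{lem}

\begin{proof}
The gauge $g$ is $1/a$-Lipschitz, $g\geq1/R$ on $\sn$, and $e^{\alpha_i}=r_ig(v_i)$. In (i), \eqref{petal} gives $g(x)\le r_i(g(v_i)+\eps/a)\le e^{\alpha_i}(1+\eps R/a)$. In (ii),
\[
|x|\le e^{-\gamma}r_i\frac{g(v_i)}{g(\bar x)}\le e^{-\gamma}(1+\eps^2R/a)\,r_i\le(1-\eps^2)r_i,
\]
and \eqref{petal} applies again.
\end{proof}

\section{Existence and Reconstruction}\label{secconv}

\begin{prop}\label{converge}
If $\mu=J(K)$ with $K\in\kno$, then $\max_i|\log(r_i/\rho_K(v_i))|\to0$ as $\eps\to0$.
\end{prop}

\begin{proof}
We use the notation of Lemma \ref{sandwich}. Fix $\eta\in(0,1)$. Constants may depend on $K$ and $\eta$, and $\eps$ is small.

\smallskip
\textit{Upper bound.} Put $S(s)=\sum_{\alpha_i>s}\mu(P_i)$. Consider the probes whose contact point $x$ with $e^sK$ has its direction in a cell $P_i$ with $\alpha_i>s+\gamma$. They have measure $e^{js}S(s+\gamma)$.

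By Lemma \ref{sandwich}(ii), $x\in A_\eps$. So the contact point $y$ with $A_\eps$ exists and $y\cdot v\geq x\cdot v$. In particular, $y$ is not an interior point of $e^sK$, that is, $g(y)\geq e^s$. By Lemma \ref{sandwich}(i), the probe chooses an index $l$ with $\alpha_l\geq s-\gamma$. Therefore
\[
e^{js}S(s+\gamma)\le S(s-2\gamma)+\beta .
\]
Thus $S(s+3\gamma)\le e^{-j\eta}(S(s)+\beta)$ for all $s\geq\eta$. Iterating from $s=\eta$ and using \eqref{floor}, we get
\begin{equation}\label{small}
S(2\eta)\le e^{-j\eta\lfloor\eta/(3\gamma)\rfloor}|\mu|+\frac{\beta}{e^{j\eta}-1}=O(\eps^{2n+2}).
\end{equation}

Suppose that $\alpha_i\geq4\eta$ for some $i$. Then $A_\eps\supset e^{4\eta}\rho_K(v_i)E_i$. For $\theta\in[1/2,1)$, the ellipsoid $E_i$ contains the ball with center $\theta v_i$ and radius $2(1-\theta)\eps$. Taking $\theta=e^{-\eta/2}$, we find in $A_\eps$ a ball with center $e^{7\eta/2}r_K(v_i)$ and radius comparable to $\eps$. Its distance from $e^{3\eta}K$ is bounded below.

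By Lemma \ref{basic}(ii), a set of probes of measure at least $c\eps^j$ meets $A_\eps$ and misses $e^{3\eta}K$. By Lemma \ref{sandwich}(i), these probes choose indices with $\alpha_l>3\eta-\gamma\geq2\eta$. Hence $c\eps^j\le S(2\eta)+\beta$, which contradicts \eqref{small}. So $\max_i\alpha_i<4\eta$.

\smallskip
\textit{Lower bound.} Put $T(s)=\sum_{\alpha_i<-s}q_i$. Consider a probe that chooses an index $l$ with $\alpha_l<-s-2\gamma$. By Lemma \ref{sandwich}(i), its contact point $y$ with $A_\eps$ is an interior point of $K'=e^{-s-\gamma}K$. So its contact point $x$ with $K'$ has $x\cdot v>y\cdot v$, and hence $x\notin A_\eps$. By Lemma \ref{sandwich}(ii), $\bar x$ lies in a cell with $\alpha_i<-s$. Since $J(K')=e^{-j(s+\gamma)}\mu$, we conclude that
\[
T(s+2\gamma)\le e^{-js}\,T(s).
\]
Iterating from $s=\eta$ gives
\[
T(2\eta)\le e^{-j\eta\lfloor\eta/(2\gamma)\rfloor}(|\mu|+\beta)<\eps^{4n}.
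\]
Every quota is at least $\eps^{4n}$, so no index has $\alpha_i<-2\eta$.
\end{proof}

\begin{prop}\label{converse}
Suppose that $\mu$ is not concentrated on a closed hemisphere, and that $\Delta_\eps\to1$ along some sequence $\eps\to0$. Then $\mu=J(K)$ for some $K\in\kno$.
\end{prop}

\begin{proof}
We first show that $Q_\eps$ contains a fixed ball $aB$. By \eqref{cnu}, there is $b>0$ with $\mu\{u:u\cdot e\geq2b\}\geq b$ for every $e\in\sn$. Fix $e$ and let $\eps^2\le b$. Each cell that meets this set has $v_i\cdot e\geq b$, and hence $r_i\le h_{Q_\eps}(e)/b$, where $h$ denotes the support function. Since $E_i\subset B$, the probes that choose these indices meet the ball of radius $h_{Q_\eps}(e)/b$. Therefore
\[
b\le\big(h_{Q_\eps}(e)/b\big)^j|\sigma| ,
\]
which gives the required lower bound on $h_{Q_\eps}$.

Next we show that $Q_\eps$ stays bounded. By Lemma \ref{basic}(i), choose $R>a$ such that every convex body containing $aB$ and a point of norm $R$ has $|J|>4^j(|\mu|+1)$. Put $K'=Q_\eps\cap RB$. For small $\eps$ in the sequence, $r_i\geq\rho_{K'}(v_i)/2$ for all $i$. By Lemma \ref{sandwich}(ii), $A_\eps\supset\frac14K'$. So $|J(K')|\le4^j(|\mu|+\beta)$, which forces $Q_\eps\subset RB$.

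By the Blaschke selection theorem, a subsequence of the $Q_\eps$ converges to some $K\in\kno$, and the radial functions converge uniformly. Since $r_i\le\rho_{Q_\eps}(v_i)\le\Delta_\eps r_i$, we have $r_i/\rho_K(v_i)\to1$ uniformly in $i$. By Lemma \ref{sandwich}, $\rho_{A_\eps}\to\rho_K$ uniformly. Lemmas \ref{cont} and \ref{weak} now give $J(K)=\lim J(A_\eps)=\mu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{nec} and Theorem \ref{suff} show that (a) and (b) are equivalent. The last sentence of the theorem follows from Proposition \ref{open}.

If (a) holds, Proposition \ref{converge} gives $r_i/\rho_K(v_i)\to1$ uniformly in $i$. The points $r_K(v_i)$ become dense in $\partial K$, so $Q_\eps\to K$ and $\Delta_\eps\to1$. Conversely, (c) implies (a) by Proposition \ref{converse}. Uniqueness follows from Proposition \ref{uniq}(ii).
\end{proof}

\section{Star-Shaped Solutions}\label{secstar}

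\begin{proof}[Proof of Theorem \ref{star}\textup{(i)}]
Let $j=1$. We have $|J(A_\eps)|=|\mu|+\beta$, so the sets $A_\eps$ are uniformly bounded by Lemma \ref{basic}(i). A subsequence converges in the Hausdorff metric to a star set $A$. By Lemmas \ref{cont}(ii) and \ref{weak}, $J(A)=\mu$.

Let $\mathcal A$ be the family of all star sets with $J=\mu$. It is uniformly bounded and closed under Hausdorff limits. It is also closed under finite unions. Indeed, let $A,A'\in\mathcal A$. A contact point with $A\cup A'$ is a contact point with $A$ if its direction lies in $\{\rho_A\geq\rho_{A'}\}$, and is a contact point with $A'$ otherwise. Hence $J(A\cup A')\le\mu$. As $|J(A\cup A')|\geq|J(A)|=|\mu|$, equality holds.

The closure $A_\mu$ of the union of all members of $\mathcal A$ is a Hausdorff limit of finite unions, so it belongs to $\mathcal A$. If $\mu=J(K)$ with $K\in\kno$, then $K\subset A_\mu$ by maximality and $A_\mu\subset K$ by Proposition \ref{uniq}(iii). Conversely, if $A_\mu\in\kno$, then it solves \eqref{problem}.
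\end{proof}

\begin{proof}[Proof of Theorem \ref{star}\textup{(ii)}]
Suppose first that $\log f$ is $\ell$-Lipschitz for the geodesic distance. Fix $\Lambda>\ell/j$ and $b>\max|\log f|/j$. Let $X$ be the compact convex set of $\Lambda$-Lipschitz functions $\varphi$ on $\sn$ with $|\varphi|\le b$. Write $J_\varphi$ for the measure of the star body with radial function $e^\varphi$. Call $\varphi\in X$ a \textit{constrained solution} for a measure $\nu$ if
\[
\int(\psi-\varphi)\,d(J_\varphi-\nu)\geq0\qquad\text{for all }\psi\in X .
\]
Constrained solutions exist, by Lemmas \ref{cont} and \ref{VI}.

\smallskip
\textit{Claim.} Let $\varphi_1,\varphi_2$ be constrained solutions for $\nu_1,\nu_2$. If $\nu_2$ has full support and $\nu_1\le e^{jc}\nu_2$ with $c\geq0$, then $\varphi_1\le\varphi_2+c$.

Put $w=(\varphi_1-\varphi_2-c)_+$. The functions $\varphi_1-w=\min(\varphi_1,\varphi_2+c)$ and $\varphi_2+w=\max(\varphi_2,\varphi_1-c)$ belong to $X$. Therefore
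\begin{equation}\label{chain}
\int w\,dJ_{\varphi_1}\le\int w\,d\nu_1\le e^{jc}\int w\,d\nu_2\le e^{jc}\int w\,dJ_{\varphi_2}.
\end{equation}
On the other hand, Lemma \ref{comp} gives $J_{\varphi_1}\{w>s\}\geq e^{j(c+s)}J_{\varphi_2}\{w>s\}$ for $s>0$. Integrating in $s$,
\[
\int w\,dJ_{\varphi_1}\geq e^{jc}\int\frac{e^{jw}-1}{j}\,dJ_{\varphi_2}.
\]
Since $e^{jw}-1>jw$ when $w>0$, it follows that $\int w\,dJ_{\varphi_2}=0$. By \eqref{chain}, $\int w\,d\nu_2=0$. So $w\equiv0$, which proves the claim.

\smallskip
Let $\varphi$ be a constrained solution for $f\sigma$. A constant $a\in[-b,b]$ is a constrained solution for $e^{ja}\sigma$, so the claim gives $|\varphi|\le\max|\log f|/j<b$.

Given $u,u'\in\sn$ at distance $\delta$, choose a rotation $\vartheta$ that sends $u$ to $u'$ and moves no point by more than $\delta$. Then $\varphi\circ\vartheta$ is a constrained solution for $(f\circ\vartheta)\sigma\le e^{\ell\delta}f\sigma$. By the claim, $\varphi(u')\le\varphi(u)+\ell\delta/j$. Thus $\varphi$ is $\ell/j$-Lipschitz.

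Neither constraint is active, so $\varphi\pm s\psi\in X$ for every Lipschitz function $\psi$ and all small $s$. Hence $J_\varphi=f\sigma$.

Now let $f$ be continuous and positive. Approximate $\log f$ uniformly by Lipschitz functions $\log f_k$, and let $\varphi_k$ be the corresponding solutions. By \eqref{hom} and Proposition \ref{uniq}(i),
\[
\max|\varphi_k-\varphi_l|\le\frac1j\max|\log f_k-\log f_l| .
\]
So the $\varphi_k$ converge uniformly, and the limit is a solution by Lemma \ref{cont}. It is the only star body that solves the problem, by Proposition \ref{uniq}(i). Every member of $\kno$ is a star body, so the final assertion of the theorem follows.
\end{proof}

\begin{rmk}
For $j\geq2$, not every measure comes from a star set. The measure $J(A)$ vanishes on each set whose cone is missed by almost all flats of dimension $n-j$, and in particular on points. We do not know the exact range of $J$ on star sets when $j\geq 2$. Theorem \ref{main} does not depend on this question.
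\end{rmk}

\section{Appendix}

We record the two known results used above. The first is a case of the local Crofton formula; see \cite{Fed} and \cite[Section 4.4]{Sch}.

\begin{thm}\label{crofton}
There is a constant $c_{n,j}>0$ such that, for every convex body $K\subset\rn$ and every Borel set $\eta\subset\rn$,
\[
C_j(K,\eta)=c_{n,j}\int C_0(K\cap F,\eta)\,dF .
\]
The integral is taken over the flats of dimension $n-j$ with respect to their invariant measure.
\end{thm}

Here $C_0(K\cap F,\eta)$ is the measure of the set of unit vectors that are outer normals to $K\cap F$ at points of $\eta$. The support points of $K\cap F$ for a given vector depend only on the direction of its component parallel to $F$, and that direction is uniformly distributed. So, for a suitable normalization of $m$, the formula reads $C_j(K,\eta)=m\{z:p_K(z)\in\eta\}$.

The second result is the existence theorem for variational inequalities of Hartman and Stampacchia \cite{HS}, in the form given by Browder \cite{Br}. We include the short proof.

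\begin{lem}\label{VI}
Let $X\subset C(\sn)$ be nonempty, compact and convex. Let $\varphi\mapsto\nu_\varphi$ be a weakly continuous map from $X$ to the signed measures on $\sn$, with bounded total variation. Then some $\varphi\in X$ satisfies $\int(\psi-\varphi)\,d\nu_\varphi\geq0$ for all $\psi\in X$.
\end{lem}

\begin{proof}
Otherwise the open sets $O_\psi=\{\varphi:\int(\psi-\varphi)\,d\nu_\varphi<0\}$ cover $X$. Choose a finite subcover $O_{\psi_1},\ldots,O_{\psi_k}$ and a subordinate partition of unity $\chi_1,\ldots,\chi_k$. By Brouwer's theorem, the map $\varphi\mapsto\sum_i\chi_i(\varphi)\psi_i$ has a fixed point $\varphi$ in $\conv\{\psi_1,\ldots,\psi_k\}$. Then $0=\sum_i\chi_i(\varphi)\int(\psi_i-\varphi)\,d\nu_\varphi<0$, a contradiction.
\end{proof}

\end{document}
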